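\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[hmargin=2cm,vmargin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\G}{\mathbb G}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Moment levels of quantum permutation groups]{A polylogarithmic bound on the moment level of quantum permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moment level of a proper quantum subgroup of $S_N^+$ is the first order at which its moments differ from those of $S_N^+$. McCarthy showed that a quantum group strictly between $S_N$ and $S_N^+$ has level at least seven. Here the level is bounded from above, without assuming that the subgroup contains $S_N$. For $N\geq5$, every proper quantum subgroup has level at most $10^4(\log N)^2$. Every finite quantum subgroup has level at most six, and this is sharp. Both bounds hold for all subfactor planar algebras of integer index, with finite depth in place of finiteness.
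\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wang's quantum permutation group $S_N^+$ \cite{wan} strictly contains $S_N$ for $N\geq4$. The classification of the quantum subgroups of $S_4^+$ by Banica--Bichon \cite{bb1} suggested the following.

\begin{conj}[The Maximality Conjecture]
There is no \emph{exotic} quantum permutation group, that is, no quantum group $S_N\lneq\G\lneq S_N^+$.
\end{conj}

Banica--Curran--Speicher \cite{bcs} excluded easy counterexamples. Banica \cite{ba2} settled $N=5$, and excluded counterexamples of easiness level two. McCarthy \cite{mcc} reached easiness level three, and also advanced a second approach, by moments, which is the subject of this paper.

Let $N\geq4$, and let $\G\leq S_N^+$ have fundamental representation $u$ and Haar state $h$. The space $\hom_{\G}(0,n)$ of fixed vectors of $u^{\otimes n}$ contains the span $\hom_{\mathcal{NC}}(0,n)$ of the non-crossing partition vectors, whose dimension is the Catalan number $C_n$. By Tannaka--Krein duality, the two spaces agree for all $n$ only when $\G=S_N^+$. So a proper quantum subgroup has a finite \emph{moment level}
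$$k(\G):=\min\{n\colon \dim\hom_{\G}(0,n)>C_n\},\qquad\text{where}\quad \dim\hom_{\G}(0,n)=h\big((u_{11}+\dots+u_{NN})^n\big).$$
For example, $k(S_N)=4$. Extending an argument of Freslon--Speicher for order five, McCarthy proved maximality at moment level six, which can be stated as follows.

\begin{theorem}[McCarthy (\cite{mcc}, Theorem C)]\label{mccarthy}
An exotic quantum permutation group has $k(\G)\geq7$.
\end{theorem}

Results of this kind remove the lowest levels one at a time. The main result here removes all but $O(\log^2N)$ levels at once, and it does so for every quantum subgroup, whether or not it contains $S_N$. Logarithms are natural.

\begin{thmx}[Theorem \ref{main}]\label{A}
Let $N\geq5$. Every proper quantum subgroup $\G\lneq S_N^+$ satisfies
$$k(\G)\leq10^4(\log N)^2.$$
\end{thmx}

For finite quantum groups the bound is absolute, and it is the level treated in \cite{mcc}.

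\begin{thmx}[Theorem \ref{main}]\label{B}
Let $N\geq4$. Every finite quantum subgroup $\G\leq S_N^+$ satisfies $k(\G)\leq6$. The value six is attained at $N=4$.
\end{thmx}

Both statements are proved for subfactor planar algebras $P$. The level $k(P)$ is defined in the same way, and $k(P)-1$ is the \emph{supertransitivity} of $P$.

\begin{thmx}[Theorems \ref{infinite} and \ref{finite}]\label{C}
Let $P$ be a subfactor planar algebra of index $N$ that is not Temperley--Lieb.
\begin{enumerate}
\item If $P$ has infinite depth and $N\geq5$ is any real number, then $k(P)\leq10^4(\log N)^2$.
\item If $P$ has finite depth and $N\geq4$ is an integer, then $k(P)\leq6$.
\end{enumerate}
\end{thmx}

Jones asked whether the supertransitivity of such planar algebras is bounded above index four (\cite{jo2}, Question 3.2.3). The largest known value is seven \cite{bmps}. Bounds follow from the classification at small index \cite{jms}, and Calegari--Morrison--Snyder \cite{cms} obtained bounds for families of finite graphs that differ only in the length of the initial arm. Theorem \ref{C} gives a bound independent of $N$ only in the finite depth case. Whether Theorem \ref{A} holds with an absolute constant is left open.

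Theorem \ref{A} reduces topological generation of $S_N^+$ to a single rank condition (Corollary \ref{gen}). Together with Theorem \ref{mccarthy}, the results also show that an exotic quantum permutation group would be infinite and would have $N\leq15$ (Corollary \ref{exotic}). The values $6\leq N\leq15$ are not settled here.

\medskip

The proof starts from the fact that, at the level $k$, the Jones--Wenzl object $f_{k-1}$ embeds in $f_{k+1}$. After its trace is subtracted, the corresponding projection has a rotation of small norm. This gives an inequality for each vertex of the principal graph, which is then summed against an almost extremal vector.

Several ingredients are borrowed. Rotations of boxes that are quadratic in a lowest weight vector were studied by Jones \cite{jo2}. Bounding an operator norm by a Hilbert--Schmidt norm and a large multiplicity is the device of Sarnak--Xue \cite{sax} and Gowers \cite{gow}. Spectral gaps were derived from local data in tensor categories by Vaes--Valvekens \cite{vav}, following \.Zuk. Lemma \ref{carne} adapts Carne's argument \cite{car}. The finite case rests on Siegel's trace bound \cite{sie}, which Thompson applied to zeros of characters, and Gelaki--Naidu--Nikshych \cite{gnn} applied to modular categories.

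\medskip

Section \ref{planar} collects the background. The rotation estimate is proved in Section \ref{rotation}, and a spectral gap is deduced from it in Section \ref{gapsec}. Section \ref{moment} proves the three theorems, and Section \ref{maxi} returns to generation and maximality.

\subsection{Notation}
The Chebyshev polynomials are normalised by $U_0=1$, $U_1(x)=x$ and $U_{n+1}=xU_n-U_{n-1}$. If $x=w+w^{-1}$ with $w\geq1$, then
\begin{equation}\label{cheb}
U_n(x)=w^n(1+w^{-2}+\dots+w^{-2n}).
\end{equation}
Hence, for $x'=w'+w'^{-1}$ with $w'\geq w$,
\begin{equation}\label{cheb2}
w^mU_n(x)\leq U_{n+m}(x)\leq x^mU_n(x),\qquad U_n(x')\leq(w'/w)^nU_n(x).
\end{equation}
The recurrence shows that $U_{n+1}/U_n$ is increasing on $[2,\infty)$. Throughout,
$$N=\delta^2,\qquad \delta=q+q^{-1},\qquad d_n=U_n(\delta),\qquad \mu=\omega+\omega^{-1}\qquad(q,\omega\geq1).$$

\section{Planar Algebras}\label{planar}

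The facts recalled here can be found in \cite{jo1,jo2,jms}. Let $P$ be a subfactor planar algebra of index $N\geq4$. Its projections form a rigid $\mathrm C^*$-2-category, generated by a single string $X$ and its conjugate. Write $X^n$ for an alternating tensor product of $n$ strings, so that $P_n=\End(X^n)\cong\hom(\one,X^{2n})$. Shadings are suppressed: each formula uses the shadings for which it makes sense.

The unnormalised spherical trace is $\Tr$, and $\|T\|_2^2=\Tr(T^*T)$. The norm $\|\cdot\|_2$, unlike the operator norm $\|\cdot\|$, is unchanged when strings are bent. The Jones--Wenzl projection $f_n\in P_n$ has trace $d_n$, and
\begin{equation}\label{fusion}
f_m\otimes f_n\cong\bigoplus_{j=0}^{\min(m,n)}f_{m+n-2j},
\end{equation}
where the $j$-th summand is embedded by $j$ nested cups joining the two factors.

The vertices of the \emph{principal graph} are the classes of simple summands of the $X^n$, with the shading on the right fixed. The graph is connected and locally finite, and $P$ has \emph{finite depth} when it is finite. Its adjacency matrix $\Gamma$ is symmetric, and
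$$U_n(\Gamma)_{zx}=\dim\hom(z,f_n\otimes x)\geq0.$$
The dimensions $d_x\geq1$ of the vertices form a function $d$ with $\Gamma d=\delta d$. As an operator on $\ell^2$, $\|\Gamma\|\leq\delta$.

If $P$ is not Temperley--Lieb, its \emph{level} $k(P)$ is the least $n$ with $\dim P_n>C_n$.

\begin{lemma}\label{low}
Let $k=k(P)$. For either shading, $\dim\hom(f_i,f_j)=\delta_{ij}$ whenever $i+j<2k$. The object $f_k$ is not simple, and $f_{k-1}$ is isomorphic to a subobject of $f_{k+1}$.
\end{lemma}
\begin{proof}
By rotation, $\dim P_n$ does not depend on the shading. The object $X^{2n}$ is a direct sum of objects $f_{2j}$ with $j\leq n$, in which $\one$ occurs $C_n$ times and $f_{2n}$ occurs once. Therefore $k$ is the least $j\geq1$ with $\hom(\one,f_{2j})\neq0$. Now apply \eqref{fusion} and Frobenius reciprocity.
\end{proof}

If $\G\leq S_N^+$ has $\dim\hom_\G(0,1)>1$, then $k(\G)=1$. Otherwise $\G$ is \emph{transitive}, and the following applies.

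\begin{theorem}[Banica \cite{ba1}]\label{banica}
For transitive $\G\leq S_N^+$, the spaces $\hom_\G(0,n)$ form a subfactor planar algebra $P(\G)$ of index $N$, contained in the spin planar algebra.
\end{theorem}

Thus $k(P(\G))=k(\G)$, and $\mathbb H\leq\G$ gives $P(\G)\subseteq P(\mathbb H)$ for transitive $\mathbb H$. Here $X\otimes\overline X=u$. The even vertices are the irreducible representations of $\G$, and $\Gamma^2$ acts on them by tensoring with $u$.

\section{A Rotation Estimate}\label{rotation}

In this section and the next, $P$ has level $5\leq k<\infty$. Put
$$a=\lfloor(k-1)/2\rfloor\geq2,\qquad b=k+1-a.$$
For each shading, choose a projection $p\leq f_{k+1}$ equivalent to $f_{k-1}$, and define
$$R=p-\frac{d_{k-1}}{d_{k+1}}f_{k+1},\qquad W=U_{k-1}-\frac{d_{k-1}}{d_{k+1}}U_{k+1}.$$
Then $\Tr R=0$, $\|R\|\leq1$ and $\|R\|_2^2\leq d_{k-1}$.

Let $\rho_n\colon\one\to X^n\otimes\overline{X^n}$ and $\rho_n'\colon\one\to\overline{X^n}\otimes X^n$ consist of $n$ nested cups. Regard $R$ as an element of $\End(X^b\otimes X^a)$, and rotate it to
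$$\widehat R=(1\otimes1\otimes\rho_a^*)(1\otimes R\otimes1)(\rho_b'\otimes1\otimes1)\colon X^a\otimes\overline{X^a}\longrightarrow\overline{X^b}\otimes X^b.$$

\begin{lemma}\label{small}
The partial trace of $R$ over its two leftmost strings is zero, as is that over its two rightmost strings. Moreover,
$$\|\widehat R\|^2\leq d_{k-1}/d_{2a-2}\leq\delta^3.$$
\end{lemma}
\begin{proof}
Each partial trace lies in $\End(f_{k-1})=\mathbb Cf_{k-1}$ and has trace zero, so it vanishes.

As $R=(f_b\otimes f_a)R(f_b\otimes f_a)$, the map $\widehat R$ is supported on $f_a\otimes\overline{f_a}\cong\bigoplus_{j=0}^af_{2a-2j}$. Composing $\widehat R$ with two nested cups in the middle closes the two rightmost strings of $R$. So $\widehat R$ vanishes on the summands with $j\geq2$.

The remaining summands $f_{2a}$ and $f_{2a-2}$ are simple and inequivalent, because $2a\leq k-1$. Hence $\widehat R^*\widehat R$ acts on them by scalars $s,s'\geq0$, and
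$$sd_{2a}+s'd_{2a-2}=\|\widehat R\|_2^2=\|R\|_2^2\leq d_{k-1}.$$
This gives the first inequality. The second follows from \eqref{cheb2}, as $(k-1)-(2a-2)\leq3$.
\end{proof}

Now let $Q\supseteq P$ be any subfactor planar algebra containing $P$ as a planar $*$-subalgebra. The main case is $Q=P$. Until the end of Section \ref{gapsec}, $\Gamma$ is the principal graph of $Q$, and $x,y,z$ are its vertices. For $\alpha\in\End(\overline{X^a}\otimes y)$ and $\beta\in\End(X^b\otimes y)$, define
$$R_\alpha=(1_{X^b}\otimes\rho_a^*\otimes1_y)(R\otimes\alpha)(1_{X^b}\otimes\rho_a\otimes1_y)\in\End(X^b\otimes y),\qquad B_y(\alpha,\beta)=\Tr(\beta R_\alpha).$$
Below, $f_n\otimes1_y$ is abbreviated to $f_n$.

\begin{lemma}\label{pairing}
The form $B_y(\alpha,\beta)$ vanishes if $\alpha=1_{X^2}\otimes\alpha'$ or $\beta=1_{X^2}\otimes\beta'$. In general,
$$|B_y(\alpha,\beta)|\leq\|\widehat R\|\,\|f_a\alpha f_a\|_2\,\|f_b\beta f_b\|_2.$$
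\end{lemma}
\begin{proof}
In the two special cases, the diagram contains one of the partial traces of Lemma \ref{small}. For the bound, note that $B_y(\alpha,\beta)=B_y(f_a\alpha f_a,f_b\beta f_b)$, and that
$$(1\otimes R_\alpha)(\rho_b'\otimes1_y)=(\widehat R\otimes1_y)(1\otimes\alpha)(\rho_a\otimes1_y).$$
Bending preserves $\|\cdot\|_2$, so $\|R_\alpha\|_2\leq\|\widehat R\|\|\alpha\|_2$. Cauchy--Schwarz finishes the proof.
\end{proof}

The morphism $R\otimes1_x$ acts by composition on the Hilbert space
$$\hom(z,X^b\otimes X^a\otimes x)=\bigoplus_y\hom(z,X^b\otimes y)\otimes\hom(y,X^a\otimes x).$$
Let $t(x,y,z)$ be the ordinary trace of its compression to the summand indexed by $y$. For a function $\psi$ on the vertices, let $\psi_{n,y}\in\End(X^n\otimes y)$ be the central element that acts as $\psi(x)$ on each simple summand $x$.

\begin{proposition}\label{key}
For all vertices $x,y,z$,
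\begin{equation}\label{t1}
\sum_yt(x,y,z)=W(\Gamma)_{zx},\qquad|t(x,y,z)|\leq U_a(\Gamma)_{yx}U_b(\Gamma)_{yz}.
\end{equation}
For each $y$, and all real functions $v,w$ on the vertices,
\begin{equation}\label{t2}
\sum_{x,z}v(x)w(z)t(x,y,z)=d_yB_y\big((v/d)_{a,y},(w/d)_{b,y}\big).
\end{equation}
The absolute value of this sum is at most
\begin{equation}\label{t3}
\|\widehat R\|\Big(\sum_xU_a(\Gamma)_{yx}\,v(x)^2\frac{d_y}{d_x}\Big)^{1/2}\Big(\sum_zU_b(\Gamma)_{yz}\,w(z)^2\frac{d_y}{d_z}\Big)^{1/2}.
\end{equation}
\end{proposition}
\begin{proof}
On $\hom(z,X^{k+1}\otimes x)$, the projections $p$ and $f_{k+1}$ have ranks $U_{k-1}(\Gamma)_{zx}$ and $U_{k+1}(\Gamma)_{zx}$. This gives the identity in \eqref{t1}. The projection $f_b\otimes f_a$ preserves the summand indexed by $y$, and has rank $U_a(\Gamma)_{yx}U_b(\Gamma)_{yz}$ there. Since $R$ is a contraction supported under $f_b\otimes f_a$, the inequality follows.

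Choose a basis of $\hom(y,X^a\otimes x)$ consisting of isometries $V_i$ with orthogonal ranges. Bend $V_i^*$ to
$$Y_i=(1\otimes V_i^*)(\rho_a'\otimes1_x)\colon x\longrightarrow\overline{X^a}\otimes y.$$
Then $\Tr(Y_i^*Y_j)=\delta_{ij}d_y$, so $\sum_iY_iY_i^*=(d_y/d_x)\pi_x$, where $\pi_x$ is the projection onto the $x$-isotypic component. Straightening the strings gives
$$R_{Y_iY_i^*}=(1\otimes V_i^*)(R\otimes1_x)(1\otimes V_i).$$
Multiply by $\pi_z\in\End(X^b\otimes y)$, apply $\Tr$, and sum over $i$ to obtain
$$\frac{d_y}{d_x}B_y(\pi_x,\pi_z)=d_z\,t(x,y,z).$$
Now \eqref{t2} follows by bilinearity. Finally,
$$\|f_a(v/d)_{a,y}f_a\|_2^2=\sum_xU_a(\Gamma)_{yx}\,v(x)^2/d_x,$$
and similarly for $w$, so \eqref{t3} follows from Lemma \ref{pairing}.
\end{proof}

\section{A Spectral Gap}\label{gapsec}

\begin{proposition}\label{gap}
If $\mu=\omega+\omega^{-1}\in[2,\delta)$ lies in the spectrum of the principal graph of $Q$, then
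$$(\omega/q)^{k-1}\leq(N+\mu^2-2)\,q^{-a}.$$
\end{proposition}
\begin{proof}
Put $\phi_n=U_n(\mu)/d_n$, so that $0<\phi_2<1$. Let $v\in\ell^2$ be a real unit vector, and let $\psi=v/d$. For $n\in\{a,b\}$, consider the self-adjoint element
$$D_{n,y}=\psi_{n,y}-\phi_2\,1_{X^2}\otimes\psi_{n-2,y}.$$
By \eqref{t1}, \eqref{t2} and the first part of Lemma \ref{pairing},
\begin{equation}\label{centred}
\langle v,W(\Gamma)v\rangle=\sum_yd_yB_y(D_{a,y},D_{b,y}).
\end{equation}
The rearrangement is justified by the inequality in \eqref{t1}.

Since $f_n\leq f_2\otimes f_{n-2}$,
$$\|f_nD_{n,y}f_n\|_2^2\leq\Tr\big((f_2\otimes f_{n-2}\otimes1_y)D_{n,y}^2\big).$$
Decompose $f_{n-2}\otimes y$ into simple objects $x'$, and then $f_2\otimes x'$ into simple objects $x$. On such a summand, $D_{n,y}$ is the scalar $\psi(x)-\phi_2\psi(x')$. Using $U_j(\Gamma)d=d_jd$ gives
\begin{align*}
\sum_yd_y\|f_nD_{n,y}f_n\|_2^2&\leq d_{n-2}\sum_{x,x'}U_2(\Gamma)_{xx'}\,d_xd_{x'}\big(\psi(x)-\phi_2\psi(x')\big)^2\\
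&=d_{n-2}\big((1+\phi_2^2)d_2-2\phi_2\langle v,U_2(\Gamma)v\rangle\big).
\end{align*}
Let $v$ run through approximate eigenvectors for $\mu$. The last expression tends to $d_{n-2}d_2(1-\phi_2^2)$. So \eqref{centred}, Lemma \ref{pairing} and Cauchy--Schwarz give
$$d_{k-1}(\phi_{k-1}-\phi_{k+1})=W(\mu)\leq\|\widehat R\|\,d_2\sqrt{d_{a-2}d_{b-2}}\,(1-\phi_2^2).$$

The sequence $\phi_n$ is decreasing, because $U_{n+1}/U_n$ is an increasing function. By \eqref{fusion}, $\phi_2\phi_{k-1}$ is a convex combination of $\phi_{k-3}$, $\phi_{k-1}$ and $\phi_{k+1}$, and so it is at least $\phi_{k+1}$. Thus $\phi_{k-1}-\phi_{k+1}\geq(1-\phi_2)\phi_{k-1}$. Cancel $1-\phi_2$, and apply Lemma \ref{small} and \eqref{cheb2}:
$$(\omega/q)^{k-1}\leq\phi_{k-1}\leq(1+\phi_2)d_2\Big(\frac{d_{a-2}}{d_{2a-2}}\cdot\frac{d_{b-2}}{d_{k-1}}\Big)^{1/2}\leq(1+\phi_2)d_2\,q^{-a}.$$
It remains to note that $(1+\phi_2)d_2=(N-1)+(\mu^2-1)$.
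\end{proof}

\section{Moment Level}\label{moment}

In this section $\Gamma$ is the principal graph of $P$ itself, and $k=k(P)<\infty$.

\subsection{Infinite Depth}
Proposition \ref{gap} only excludes graph norms that are large compared with the index. Smaller norms will be excluded by the weighted bound \eqref{t3}. Two lemmas on graphs are needed first.

\begin{lemma}\label{norm}
If $P$ has infinite depth and $k\geq21$, then $\|\Gamma\|\geq\frac54+\frac45$.
\end{lemma}
\begin{proof}
There is an infinite geodesic ray $x_0,x_1,\dots$ starting at $\one$. By Lemma \ref{low}, $x_j=f_j$ for $j<k$, and at least two edges lead from $x_{k-1}$ to depth $k$. If $x_{k-1}$ and $x_k$ are joined by a multiple edge, then $\|\Gamma\|\geq\sqrt5$.

Otherwise $x_{k-1}$ has a neighbour $x'$ off the ray. Set $v(x')=1/2$, set $v(x_{k-1+i})=(4/5)^{|i|}$ for $|i|\leq20$, and set $v=0$ elsewhere. Then
$$\|v\|^2\leq\tfrac14+1+\tfrac{32}9<4.81,\qquad\langle v,\Gamma v\rangle\geq1+\tfrac{80}9\big(1-(4/5)^{40}\big)>9.88,$$
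and $9.88/4.81>2.05$.
\end{proof}

\begin{lemma}\label{carne}
Suppose that $\|\Gamma\|=\mu=\omega+\omega^{-1}$ with $\omega\geq5/4$. Let $F$ be an integer-valued function on the vertices that changes by at most one along each edge. For $n\geq1$ and $r>0$, let $E_n$ be the matrix with entries $U_n(\Gamma)_{yx}$ when $F(x)>F(y)+r$, and zero otherwise. Then
$$\|E_n\|\leq2e^{-r^2/(10n)}U_n(\mu).$$
\end{lemma}
\begin{proof}
The expansion
$$\sum_{n\geq0}U_n(\mu\cos\theta)\zeta^n=\frac1{1-\mu\zeta\cos\theta+\zeta^2}=\sum_{m\geq0}\frac{((\mu-2)\zeta\cos\theta)^m}{(1-\zeta e^{i\theta})^{m+1}(1-\zeta e^{-i\theta})^{m+1}}$$
shows that $U_n(\mu\cos\theta)=\sum_{j=0}^nc_j\cos j\theta$ with all $c_j\geq0$. Hence $U_n(\Gamma)=\sum_jc_jT_j(\Gamma/\mu)$, where $T_j(\cos\theta)=\cos j\theta$.

Let $M_j(\zeta)$ be the matrix with entries $T_j(\Gamma/\mu)_{yx}\,\zeta^{F(x)-F(y)}$. It is a Laurent polynomial in $\zeta$ with exponents in $[-j,j]$. For $|\zeta|=1$ it is unitarily conjugate to the contraction $T_j(\Gamma/\mu)$. The maximum principle, applied to $\zeta^{-j}M_j(\zeta)$ on $|\zeta|\geq1$, gives $\|M_j(e^s)\|\leq e^{js}$ for $s\geq0$.

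The non-negative matrix $E_n$ is dominated entrywise by $e^{-sr}\sum_jc_jM_j(e^s)$. Therefore
$$\|E_n\|\leq e^{-sr}\sum_jc_je^{js}\leq2e^{-sr}U_n(\mu\cosh s).$$
Put $\lambda=\log\omega$, and define $\lambda'\geq\lambda$ by $\cosh\lambda'=\cosh\lambda\cosh s$. Convexity of $\log\cosh$ gives
$$(\lambda'-\lambda)\tanh\lambda\leq\log\cosh s\leq s^2/2,$$
and $\tanh\lambda\geq9/41>1/5$. By \eqref{cheb2}, $U_n(\mu\cosh s)\leq e^{5ns^2/2}U_n(\mu)$. Now take $s=r/(5n)$.
\end{proof}

\begin{theorem}\label{infinite}
If $P$ has infinite depth and index $N\geq5$, and is not Temperley--Lieb, then $k(P)\leq10^4(\log N)^2$.
\end{theorem}
\begin{proof}
Put $L=\log N>1.6$, and suppose that $k>10^4L^2$. Note that $q\geq(1+\sqrt5)/2$, and so $2N\leq q^6$. By Lemma \ref{norm}, $\mu:=\|\Gamma\|=\omega+\omega^{-1}$ with $\omega\geq5/4$. Since $\Gamma$ has non-negative entries, $\mu$ lies in its spectrum.

\smallskip\noindent
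\textbf{Step 1: $\omega\leq q^{2/3}$.}
Let $\omega_1+\omega_1^{-1}\in[2,\delta)$ be a point of the spectrum, with $\omega_1\geq1$. Proposition \ref{gap} gives
$$\omega_1^{k-1}\leq2Nq^{k-1-a}\leq q^{6+k/2},$$
so $\omega_1\leq q^{2/3}$. It remains to exclude $\mu=\delta$. In that case $\delta$ is an isolated point of the spectrum, so it has a real eigenvector $v\in\ell^2$. The identity
$$\langle v,(\delta-\Gamma)v\rangle=\frac12\sum_{x,y}\Gamma_{xy}\,d_xd_y\Big(\frac{v(x)}{d_x}-\frac{v(y)}{d_y}\Big)^2$$
shows that $v$ is a multiple of $d$. This is impossible, as $d\geq1$ and the graph is infinite.

By \eqref{cheb} and \eqref{cheb2}, it follows that
$$\frac{d_{k-1}U_{k+1}(\mu)}{d_{k+1}U_{k-1}(\mu)}\leq\frac{\omega^2}{q^2}\cdot\frac{k+2}k\leq q^{-2/3}\Big(1+\frac2k\Big)\leq\frac34,$$
and hence
\begin{equation}\label{lower}
W(\mu)\geq\tfrac14U_{k-1}(\mu).
\end{equation}
Also $U_a(\mu)\leq\omega^a/(1-\omega^{-2})\leq3\omega^a$ and $U_b(\mu)\leq\omega^{2-a}U_{k-1}(\mu)$, so
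\begin{equation}\label{product}
U_a(\mu)U_b(\mu)\leq3\omega^2U_{k-1}(\mu).
\end{equation}

\smallskip\noindent
\textbf{Step 2: test vectors.}
There are non-negative unit vectors $v_0$ with $\langle v_0,\Gamma v_0\rangle\to\mu$, and these are approximate eigenvectors for $\mu$. Let $v$ be the normalisation of
$$(\delta-\Gamma)^{-1}v_0=\sum_{n\geq0}\delta^{-n-1}\Gamma^nv_0,$$
which converges because $\mu<\delta$. The vectors $v$ are again approximate eigenvectors for $\mu$. They are strictly positive and satisfy $\Gamma v\leq\delta v$.

For adjacent $x$ and $y$, this gives $v(x)\leq\delta v(y)$, while $d_y\leq\delta d_x$. So $\psi=v/d$ satisfies $\psi(x)\leq N\psi(y)$, and
$$F=\lfloor\log_N\psi\rfloor$$
changes by at most one along each edge.

\smallskip\noindent
\textbf{Step 3: splitting the sum.}
Fix $r>0$. By \eqref{t1},
$$\langle v,W(\Gamma)v\rangle=\sum_{x,y,z}v(x)v(z)t(x,y,z)=\Sigma_1+\Sigma_2.$$
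Here $\Sigma_1$ runs over the triples with $F(x)\leq F(y)+r$ and $F(z)\leq F(y)+r$, and $\Sigma_2$ runs over the rest.

If $F(x)\leq F(y)+r$, then $\psi(x)\leq N^{r+1}\psi(y)$, that is, $v(x)d_y/d_x\leq N^{r+1}v(y)$. For each $y$, apply \eqref{t3} with both functions equal to the restriction of $v$ to $\{F\leq F(y)+r\}$. Summing over $y$,
\begin{align*}
|\Sigma_1|&\leq\|\widehat R\|N^{r+1}\sum_y\big(v(y)\,(U_a(\Gamma)v)(y)\big)^{1/2}\big(v(y)\,(U_b(\Gamma)v)(y)\big)^{1/2}\\
&\leq N^{r+2}\sqrt{U_a(\mu)U_b(\mu)}.
\end{align*}
The last line uses Cauchy--Schwarz, $\|U_n(\Gamma)\|\leq U_n(\mu)$, and $\|\widehat R\|\leq\delta^{3/2}\leq N$.

For the other sum, use the inequality in \eqref{t1} and Lemma \ref{carne}, with $a,b\leq k$:
$$|\Sigma_2|\leq\langle E_av,U_b(\Gamma)v\rangle+\langle U_a(\Gamma)v,E_bv\rangle\leq4e^{-r^2/(10k)}U_a(\mu)U_b(\mu).$$
Neither bound depends on $v$, so their sum is at least $W(\mu)$. Divide by $U_{k-1}(\mu)\geq\omega^{k-1}$, and use \eqref{lower} and \eqref{product}:
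\begin{equation}\label{final}
\frac14\leq\sqrt3\,N^{r+2}\omega^{(3-k)/2}+12\,\omega^2e^{-r^2/(10k)}.
\end{equation}

\smallskip\noindent
\textbf{Step 4: the choice of $r$.}
Put $\lambda=\log\omega>0.223$, and take $r=k\lambda/(3L)$, so that $N^r=\omega^{k/3}$. Since $k/6-3/2\geq100L$, the first term of \eqref{final} is
$$\sqrt3\,N^2\omega^{3/2-k/6}\leq\sqrt3\,N^{2-100\lambda}<\tfrac18.$$
Next,
$$\frac{r^2}{10k}=\frac{k\lambda^2}{90L^2}\geq111\lambda^2\geq24\lambda,$$
so the second term is at most $12\,\omega^{-22}\leq12(4/5)^{22}<\frac18$. This contradicts \eqref{final}.
\end{proof}

\subsection{Finite Depth}
The argument here is arithmetic, and it is independent of Sections \ref{rotation} and \ref{gapsec}.

\begin{theorem}[Siegel \cite{sie}]\label{siegel}
If $\theta\neq1$ is an algebraic integer all of whose conjugates are positive, then the mean of its conjugates is at least $3/2$.
\end{theorem}

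Suppose that $P$ has finite depth. Let $m$ be the spectral measure of $\Gamma^2$ at the vertex $\one$, so that $\int x^n\,dm=\dim P_n$. It is a probability measure carried by the eigenvalues of $\Gamma^2$. These are non-negative algebraic integers, and their conjugates are again eigenvalues.

\begin{lemma}\label{galois}
If the index is an integer, then $m$ gives equal mass to conjugate numbers.
\end{lemma}
\begin{proof}
The even vertices are the simple objects of a spherical fusion category. Their dimensions form the Perron--Frobenius eigenvector, normalised by $d_\one=1$, of an irreducible integer matrix with integer eigenvalue $N$. Hence they are rational.

On the Grothendieck ring, the coefficient of $\one$ is the functional $\sum_Ef_E^{-1}\operatorname{tr}_E$, where $E$ runs over the irreducible complex representations and the $f_E$ are the formal codegrees (\cite{lus}, Prop. 19.2). In a spherical fusion category, the formal codegrees lie in the field generated by the dimensions of the simple objects (\cite{ost}, Cor. 2.15). So they are rational here. Applying the functional to the powers of $X\otimes\overline X$ shows that all masses of $m$ are rational.

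The moments of $m$ are also rational. Therefore the image of $m$ under any Galois automorphism has the same moments as $m$. Both measures are finitely supported, so they are equal.
\end{proof}

\begin{theorem}\label{finite}
If $P$ has finite depth and integer index $N\geq4$, then $k(P)\leq6$.
\end{theorem}
\begin{proof}
Suppose that $k\geq7$, and write $m_0=m(\{0\})$ and $m_1=m(\{1\})$. By Lemma \ref{galois} and Theorem \ref{siegel},
$$1=\int x\,dm\geq m_1+\tfrac32(1-m_0-m_1),$$
that is,
\begin{equation}\label{mass}
3m_0+m_1\geq1.
\end{equation}
The polynomials $\chi_j(x)=U_{2j}(\sqrt x)$ satisfy $\int\chi_i\chi_j\,dm=\dim\hom(f_{2i},f_{2j})$. By Lemma \ref{low}, the first four of them,
$$\chi_0=1,\qquad\chi_1=x-1,\qquad\chi_2=x^2-3x+1,\qquad\chi_3=x^3-5x^2+6x-1,$$
are orthonormal in $L^2(m)$. Let $g=\chi_0-2\chi_1+3\chi_2-3\chi_3$. Then $g(0)=9$ and $g(1)=-5$, so
$$25(3m_0+m_1)\leq81m_0+25m_1\leq\int g^2\,dm=1+4+9+9=23.$$
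This contradicts \eqref{mass}.
\end{proof}

\begin{theorem}\label{main}
If $N\geq5$ and $\G\lneq S_N^+$, then $k(\G)\leq10^4(\log N)^2$. If $N\geq4$ and $\G\leq S_N^+$ is finite, then $k(\G)\leq6$, and this bound is sharp.
\end{theorem}
\begin{proof}
If $\G$ is not transitive, then $k(\G)=1$. Otherwise apply Theorem \ref{infinite} or Theorem \ref{finite} to $P(\G)$, which has finite depth when $\G$ is finite. The twisted icosahedral subgroup of $S_4^+$ found in \cite{bb1} is finite and has principal graph $E_8^{(1)}$. Its first six moments are $1,2,5,14,42,133$, while $C_6=132$, so its level is six.
\end{proof}

\section{Generation and Maximality}\label{maxi}

A magic unitary $V\in M_N(M_D(\mathbb C))$ is \emph{inner faithful} if the representation that it defines factors through no proper quantum subgroup of $S_N^+$.

\begin{corollary}\label{gen}
Let $N\geq5$ and $K=\lfloor10^4(\log N)^2\rfloor$.
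\begin{enumerate}
\item A quantum subgroup $\G\leq S_N^+$ equals $S_N^+$ if and only if $\dim\hom_\G(0,K)=C_K$.
\item A magic unitary $V$ is inner faithful if and only if the space
$$\{\xi\in(\mathbb C^N)^{\otimes K}\colon V^{\otimes K}(\xi\otimes1)=\xi\otimes1\}$$
has dimension $C_K$. In particular, inner faithfulness is an open condition on $V$.
\item Every proper quantum subgroup of $S_N^+$ is contained in a maximal one.
\end{enumerate}
\end{corollary}
\begin{proof}
If $\hom_\G(0,n)$ contains a vector outside $\hom_{\mathcal{NC}}(0,n)$, then tensoring it with singletons gives such a vector at every higher order, since capping the singletons recovers it. So (1) follows from Theorem \ref{main}.

The space in (2) is $\hom_\G(0,K)$, where $\G$ is the Hopf image of $V$ \cite{bb2}. Its dimension is at least $C_K$ and is upper semicontinuous in $V$, so (2) follows from (1).

Along an increasing chain of proper quantum subgroups, the spaces $\hom_\G(0,K)$ decrease and have dimension greater than $C_K$. Their intersection therefore also has dimension greater than $C_K$, so the chain generates a proper quantum subgroup. Zorn's Lemma gives (3).
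\end{proof}

\begin{corollary}\label{exotic}
An exotic quantum permutation group $S_N\lneq\G\lneq S_N^+$ would be infinite, and would satisfy $6\leq N\leq15$ and $7\leq k(\G)\leq10^4(\log N)^2$.
\end{corollary}
\begin{proof}
The cases $N\leq5$ are excluded by \cite{wan,bb1,ba2}. Theorem \ref{mccarthy} gives $k=k(\G)\geq7$, so Theorem \ref{main} gives every assertion except $N\leq15$.

Suppose that $N\geq16$, and apply Proposition \ref{gap} to $P(\G)\subseteq Q=P(S_N)$. On the even vertices of $Q$, the operator $\Gamma^2$ is multiplication by the permutation character. This character takes the value $N-2$ at a transposition, so $\mu=\sqrt{N-2}$ is an eigenvalue of $\Gamma$. As $k-1\leq2a+1$,
$$(\omega/q)^{2a+1}\leq2(N-2)q^{-a}.$$
Here $q^2<N-2$ and $\omega^2=N-4-\omega^{-2}>N-4.1$, so $\omega^2>q$. Since $a\geq3$, it follows that $\omega^7\leq2(N-2)q^4$, and hence
$$(N-4.1)^{7/2}<2(N-2)^3.$$
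At $N=16$ the left side exceeds $5800$ and the right side is $5488$. The ratio of the left side to the right side increases with $N$, so this is a contradiction.
\end{proof}

The dependence on $N$ in Theorem \ref{infinite} arises because the dimensions of adjacent vertices may differ by a factor as large as $\delta$, even when $\|\Gamma\|$ is small. It is this dependence that separates Theorem \ref{A} from Theorem \ref{B}.

\begin{question}
Is there an absolute bound on $k(\G)$ for all proper quantum subgroups $\G\lneq S_N^+$? Is six such a bound?
\end{question}

\end{document}
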